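# High Neumann eigenvalues are maximised by nearly regular polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Van den Berg, Bucur and Gittins proved that the unit-area rectangles maximising the $k$th Neumann eigenvalue converge to the square. We replace rectangles by all polygons with at most $n$ sides, convex or not. Maximisers exist for large $k$ and converge at a power rate to the regular $n$-gon. The same holds for Dirichlet minimisers. If $n\to\infty$ with $n\le k^{1/4-\delta}$, the Neumann limit shape is the disc. The main tool is a two-term Weyl law with explicit dependence on the polygon, whose remainder is $O(\lambda^{1/3+\varepsilon})$ for every fixed polygon.

## 1. Introduction

A *polygon* is the interior of a simple closed polygonal curve. Let $\mathcal P_n$ be the set of polygons of area 1 with at most $n$ sides. Write $L(P)$ for the perimeter. The regular $n$-gon $R_n\in\mathcal P_n$ has perimeter $L_n=2\sqrt{n\tan(\pi/n)}<5$.

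Let $0=\mu_0<\mu_1\le\cdots$ and $\lambda_1\le\lambda_2\le\cdots$ be the Neumann and Dirichlet eigenvalues. Let $N_P^+(\lambda)$ and $N_P^-(\lambda)$, respectively, count those that are at most $\lambda$.

### Previous results

Van den Berg, Bucur and Gittins [BBG], following the Dirichlet result of Antunes and Freitas [AF], showed that the unit-area rectangles maximising $\mu_k$ converge to the square at rate $O(k^{(\theta-1)/4})$. They also showed that the maximum is $4\pi k-8\sqrt{\pi k}+O(k^{(\theta+1)/4})$. Here $\theta\approx0.63$ is a lattice point exponent. Gittins and Larson [GL] improved the last remainder to $O(k^{\theta/2})$ and treated cuboids in all dimensions; see also [LL, M]. These works rely on explicit formulas for the eigenvalues.

For planar convex sets, Frank and Larson [FL2] proved that optimisers of Riesz means of any positive order converge to the disc. They note that their results also apply to convex $n$-gons. At order zero, which is the case of individual eigenvalues, they obtain the leading term and show that the inradius is much larger than the wavelength, but they obtain no limit shape. Pólya's inequality (see [TW] for a recent preprint on the Dirichlet case) likewise concerns only the leading term. The case $k=1$ of our problem is treated in [LX].

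For a fixed polygon, the two-term Weyl law with remainder $o(\lambda^{1/2})$ goes back to Vasil'ev [V] and Ivrii [I1]. Ivrii's theory gives small unspecified power savings under quantitative dynamical hypotheses [I2]. The polygon estimates of [FL1] give $O(\lambda^{1/2})$ for the counting function.

### New results

**Theorem 1.** For each $\varepsilon>0$ there are $C,k_0$ such that, for all $n\ge3$ and $k\ge\max(k_0,n^4)$:

**(i)** $\displaystyle\Big|\sup_{P\in\mathcal P_n}\mu_k(P)-\big(4\pi k-2L_n\sqrt{\pi k}\big)\Big|\le Cn^{2/3}k^{1/3+\varepsilon}$.

**(ii)** Every $P\in\mathcal P_n$ with $\mu_k(P)\ge\mu_k(R_n)$ satisfies $L(P)-L_n\le Cn^{2/3}k^{-1/6+\varepsilon}$.

Moreover:

**(iii)** For fixed $n$ and all large $k$, the supremum is attained. Every $P$ as in (ii), and in particular every maximiser, is a convex $n$-gon within Hausdorff distance $C_{n,\varepsilon}k^{-1/12+\varepsilon}$ of a congruent copy of $R_n$.

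**(iv)** Let $n_k\to\infty$ with $n_k\le k^{1/4-\delta}$ for some $\delta>0$. If $P_k\in\mathcal P_{n_k}$ and $\mu_k(P_k)\ge\mu_k(R_{n_k})$, then translates of $P_k$ converge to the disc of area 1 in the Hausdorff metric.

**(v)** Statements (i) and (iii) also hold for $\inf_{\mathcal P_n}\lambda_k$, with main terms $4\pi k+2L_n\sqrt{\pi k}$ and with the hypothesis $\lambda_k(P)\le\lambda_k(R_n)$.

To my knowledge this is new even for triangles. It follows from inequalities that are uniform over all polygons, however degenerate.

**Theorem 2.** For each $\varepsilon>0$ there are $c,C,\lambda_*>0$ such that, for all $n\ge3$, $P\in\mathcal P_n$ and $\lambda\ge\max(\lambda_*,n^4)$,
$$N_P^+(\lambda)\ge\frac{\lambda+L_n\sqrt\lambda}{4\pi}+c\,(L(P)-L_n)\sqrt\lambda-Cn^{2/3}\lambda^{1/3+\varepsilon},$$
$$N_P^-(\lambda)\le\frac{\lambda-L_n\sqrt\lambda}{4\pi}+Cn^{2/3}\lambda^{1/3+\varepsilon}.$$
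For $P=R_n$ both are equalities up to $O(n^{2/3}\lambda^{1/3+\varepsilon})$.

**Theorem 3.** For every polygon $P$ and every $\varepsilon>0$,
$$N_P^\pm(\lambda)=\frac{|P|\lambda\pm L(P)\sqrt\lambda}{4\pi}+O_{P,\varepsilon}(\lambda^{1/3+\varepsilon}).$$

Thus Sierpiński's exponent for the square holds, up to $\varepsilon$, for every polygon.

Theorem 1 applies to maximisers in any subclass of $\mathcal P_n$ containing $R_n$. For rectangles it recovers the asymptotics of [BBG, GL] with $\theta=2/3+\varepsilon$. In that subclass the number-theoretic exponents remain slightly better, and I do not improve them.

The proof of the Weyl law uses the Fourier Tauberian method with a propagation time that varies over phase space, an idea due to Seeley [S] and Ivrii. The main new step is a count of nearly periodic billiard trajectories (Lemma 8). Thin parts of a polygon are cut out and treated by Pólya's tiling argument [P].

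We may assume $0<\varepsilon<1/12$. Unless stated otherwise, constants, including those in $\lesssim$, depend only on $\varepsilon$.

## 2. A uniform Weyl law: statement and preliminaries

We rescale so that $\lambda=1$. A *polygonal set* $\Omega$ is a finite union of polygons with disjoint closures. Let it have area $A$ and $n$ sides in total. Give each side a sign, $+$ for the Neumann condition and $-$ for the Dirichlet condition. Let $L_\pm$ be the total length of the sides of each sign.

Let $H$ be the corresponding Laplacian, with real orthonormal eigenfunctions $u_j$ and eigenvalues $\omega_j^2$. Put
$$e(x)=\sum_{\omega_j\le1}u_j(x)^2,\qquad N=N(\Omega)=\int_\Omega e .$$

Distances in $\overline\Omega$ are intrinsic. Let $d(x)$ and $r(x)$ be the distances from $x$ to the nearest and second nearest closed side. Both are 1-Lipschitz, and $r$ vanishes at vertices. The open ball of radius $r(x)$ about $x$ is a Euclidean disc, possibly cut by the line of the nearest side. Put
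$$Z_t=\{r\le t\},\qquad \mathcal L(t)=\mathcal L_\Omega(t)=\operatorname{length}(\partial\Omega\cap Z_t).$$

**Theorem 4.** Let $T\ge T_0(\varepsilon)$ and $W=T^{1/2+\varepsilon}$. Suppose that $m\ge n$ and $\mathcal L(t)\le mt$ for all $t\ge W$. Then
$$\Big|N-\frac{A+L_+-L_-}{4\pi}\Big|\lesssim\frac AT+m(W+n)\log^2(A+mT).$$

We keep these hypotheses through Section 4.

### Coverings

**Lemma 5.** For each $t>0$ there is a set $V_t\subset\partial\Omega$ containing all vertices, with $\#V_t\lesssim m\max(1,W/t)$, such that $Z_t$ lies within distance $2t$ of $V_t$. In particular $|Z_t|\lesssim mt\max(t,W)$.

*Proof.* Divide each side longer than $t$ into intervals with lengths in $[t/2,t]$. Take all vertices, and the endpoints of those intervals that meet $Z_{2t}$. These intervals lie in $Z_{3t}$, so there are at most $2\mathcal L(3t)/t$ of them. A boundary point nearest to a point of $Z_t$ lies in $Z_{2t}$, hence within $t$ of $V_t$. ∎

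Consider the *collar* of points $q+s\mathbf n(q)$, where $q\in\partial\Omega$, $\mathbf n$ is the inner normal, and $0<s<r(q)/3$. Such a point has $d=s<r/2$ and has $q$ as its unique nearest boundary point. The parametrisation is therefore injective and area-preserving, which gives
$$\operatorname{length}(\partial\Omega\setminus Z_t)\le 3A/t.\tag{1}$$
The collar contains every point with $0<d<r/4$.

Summing over dyadic values of $r$, using Lemma 5, (1) and $T^{1/2}\le W$, we get
$$\int_{2<r\le201W}\frac{dx}{r}\lesssim mW\log T,\qquad \int_\Omega(1+r)^{-3/2}+\int_{\partial\Omega}(1+r)^{-1/2}\lesssim mW+\frac AT.\tag{2}$$

### Unfolding

Let $G=(\mathbb Z/2)^2$ have generators $g_\pm$, and let $\chi$ be the character with $\chi(g_\pm)=\pm1$. In $\overline\Omega\times G$, identify $(q,g)$ with $(q,gg_\pm)$ when $q$ lies on a side of sign $\pm$, and delete the vertices. This gives a flat surface $S$ with an isometric $G$-action and a projection $\Pi:S\to\overline\Omega$.

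Extend functions on $\Omega$ by $\tilde u(x,g)=\chi(g)u(x)$. By the reflection principle, $\tilde u_j$ is smooth and $-\Delta\tilde u_j=\omega_j^2\tilde u_j$.

An *unfolding* at $x\in\Omega$ is a local isometry $F:U\to S$, where $U\subset\mathbb R^2$ is open and convex, $0\in U$ and $F(0)=(x,1)$. The map $\Pi F$ is 1-Lipschitz and sends segments to billiard trajectories. We use two kinds of unfolding.

* On $U=B(0,r(x))$, the map $\Pi F$ is a rigid motion followed by folding along the nearest side. It is at most two-to-one.
* Let $X_{x,\theta}(\tau)$ be the unit-speed billiard trajectory from $x$ in direction $\theta$. Suppose it stays at distance at least $\delta$ from the vertices for $|\tau|\le t$. The exponential maps of $S$ along it glue to an unfolding on the open $\delta$-neighbourhood of $I_t=[-t,t]\times\{0\}$. We take $dF(0)$ to be rotation by $\theta$, so that $\Pi F(\tau,0)=X_{x,\theta}(\tau)$.

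A *return* is an isometry $\gamma$ of $\mathbb R^2$ such that $\gamma0\in U$ and $F\gamma=gF$ near $0$ for some $g\in G$. Put $\chi(\gamma)=\chi(g)$. The identity $F\gamma=gF$ persists on the convex set $U\cap\gamma^{-1}U$. Returns correspond bijectively to the points $\gamma0\in(\Pi F)^{-1}(x)$.

Let $\Gamma_x$ consist of the identity and, if $2d(x)<r(x)$, the reflection in the line of the nearest side. These are exactly the returns for $U=B(0,r(x))$. For any unfolding, a return outside $\Gamma_x$ therefore has $|\gamma0|\ge r(x)$.

For $\varphi\in C_c^\infty(U)$ define $F_*\varphi$ by $\int_\Omega(F_*\varphi)u=\int_U\varphi\,(\tilde u\circ F)$. It is a signed sum of $\varphi$ over the fibres of $\Pi F$. Testing against the $u_j$ shows that $F_*\varphi$ lies in the domain of $H$ and
$$HF_*\varphi=F_*(-\Delta\varphi).\tag{3}$$
If $\operatorname{supp}\psi\subset B(0,W)\subset U$ and $\operatorname{supp}\varphi$ is at distance more than $W$ from $\partial U$, then
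$$\langle F_*\varphi,F_*\psi\rangle=\sum_{\text{returns }\gamma}\chi(\gamma)\langle\varphi,\psi\circ\gamma^{-1}\rangle.\tag{4}$$
Indeed, a coincidence $F(w)=gF(z)$ with $w\in\operatorname{supp}\varphi$ and $z\in\operatorname{supp}\psi$ determines an isometry $\gamma$ with $\gamma z=w$ and $F\gamma=gF$ near $z$. Since $|\gamma0-w|<W$, this $\gamma$ is a return.

### Local estimates

Let $\mathbf 1$ be the indicator function of $[-1,1]$. For $s\ge1$ there are real even Schwartz functions $f_s^\pm$, whose Fourier transforms are uniformly bounded and supported in $[-s,s]$, such that
$$f_s^-\le\mathbf 1\le f_s^+,\qquad (f_s^+-f_s^-)(\omega)\lesssim w_s(\omega):=(1+s|\omega-1|)^{-10}\quad(\omega\ge0).\tag{5}$$
To construct them, take an even Schwartz function $\phi\ge0$ with $\int\phi=1$ and $\operatorname{supp}\hat\phi\subset[-1,1]$. Put $\Phi(u)=\int_u^\infty\phi$. A large multiple $B$ of $\phi*\Phi(|\cdot|-1)$ satisfies $B(u)\ge\Phi(|u|)$. Set
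$$f_s^\pm(\omega)=(\mathbf 1*s\phi(s\,\cdot))(\omega)\pm\big[B(s(\omega-1))+B(s(\omega+1))\big].$$

Write $|D|=\sqrt{-\Delta}$ on $\mathbb R^2$. The kernel of $\mathbf 1(|D|)$ is $\kappa(|y-z|)$, where $\kappa(s)=J_1(s)/(2\pi s)$. We have
$$\kappa(0)=\frac1{4\pi},\qquad|\kappa(s)|\lesssim(1+s)^{-3/2},\qquad\int_0^\infty\kappa(2s)\,ds=\frac1{4\pi}.$$
Define $e_0(x)=\sum_{\gamma\in\Gamma_x}\chi(\gamma)\kappa(|\gamma0|)$. In the collar it equals $1/4\pi\pm\kappa(2s)$. Elsewhere it equals $1/4\pi+O((1+r)^{-3/2})$. So (2) gives
$$\int_\Omega e_0=\frac{A+L_+-L_-}{4\pi}+O(mW+A/T).\tag{6}$$

**Lemma 6.** If $r(x)\ge2$, then $|e(x)-e_0(x)|\lesssim1/r(x)$.

*Proof.* Let $s=r(x)/2$ and $f=f_s^\pm$. The convolution kernel $K$ of $f(|D|)$ is smooth and radial. It is supported in $|z|\le s$ by finite propagation speed. By the mean value property for the Helmholtz equation, $\langle F_*K,u_j\rangle=f(\omega_j)u_j(x)$. By (3) and interior regularity, the eigenfunction expansion of $F_*K$ converges at $x$. Thus
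$$\sum_jf(\omega_j)u_j(x)^2=\sum_{\gamma\in\Gamma_x}\chi(\gamma)K(\gamma0).$$
By (5), the two choices of $f$ bound $e(x)$ from above and below, and $\sup_z|K(z)-\kappa(|z|)|\lesssim1/s$. ∎

**Lemma 7.** $\int_{Z_2}e\lesssim(mW+n^2)\log(2+N)$.

*Proof.* Cover $Z_2$ by the $O(mW)$ intrinsic balls of radius 5 about $V_2$. A ball containing no vertex is a piece of a disc cut along disjoint full chords, so it is convex. The other balls lie in the Euclidean discs of radius 10 about the vertices. Intersect these discs with the triangles of a triangulation of $\Omega$. In this way $Z_2$ is covered by $O(mW+n^2)$ convex sets $Y\subset\overline\Omega$ of bounded diameter.

On the span of the $u_j$ with $\omega_j\le1$, let $1\ge a_1\ge\dots\ge a_N$ be the eigenvalues of the form $\int_Y|u|^2$. A grid divides $Y$ into at most $i^2$ convex cells of diameter $O(1/i)$. If $u$ has mean zero on each cell, the Poincaré inequality for convex sets (with constant $\operatorname{diam}^2/\pi^2$ [PW]) gives
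$$\int_Y|u|^2\lesssim i^{-2}\|\nabla u\|^2\le i^{-2}\|u\|^2.$$
Hence $a_{i^2+1}\lesssim i^{-2}$, and $\int_Ye=\sum a_j\lesssim\log(2+N)$. ∎

## 3. Nearly periodic trajectories

The billiard flow is defined almost everywhere and preserves the measure $\mathrm{vol}=dx\,d\theta$. A trajectory that meets a set $Y$ spends time at least $2a$ in its $a$-neighbourhood $Y^a$. Therefore
$$\mathrm{vol}\{(x,\theta):X_{x,\theta}([-10t,10t])\cap Y\ne\emptyset\}\lesssim(1+t/a)\,|Y^a|.\tag{7}$$

Let $\mathbf e=(1,0)$, and let $\gamma'$ denote the linear part of an isometry $\gamma$. For $W\le t\le T$, call $(x,\theta)$ *$t$-recurrent* if:

* $r(x)\le3t$;
* the trajectory stays at distance at least $6W$ from the vertices for $|\tau|\le10t$;
* the unfolding along it has a return $\gamma$, with $\gamma0=(p,p')$, such that
$$t\le|p|\le2t,\qquad|p'|\le5W,\qquad|\gamma'\mathbf e-\mathbf e|\le W/T.$$

**Lemma 8.** The $t$-recurrent points have volume $O(mWt\log T)$.

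*Proof.* Let $\rho$ be the distance to $V=V_{3t}$, so that $\#V\lesssim m$. Define the *clearance*
$$\delta(x,\theta)=\min_{|\tau|\le10t}\rho(X_{x,\theta}(\tau)).$$
At a recurrent point, $\delta\le6t$ by Lemma 5. We show that recurrent directions are approximate strict local maxima of the clearance. Put $C_1=1400$.

*Claim.* If $(x,\theta)$ is $t$-recurrent and $\delta=\delta(x,\theta)>3C_1W$, then
$$\delta(x,\theta+\varphi)\le\delta-t|\varphi|+3C_1W\qquad\text{for }|\varphi|\le\delta/(20t).\tag{8}$$

Unfold on the $\delta$-neighbourhood $U$ of $I=I_{10t}$. The function $\tilde\rho=\rho\circ\Pi F$ is 1-Lipschitz, and $\tilde\rho(\gamma z)=\tilde\rho(z)$ whenever $z,\gamma z\in U$.

Let $\gamma_0(z)=(z_1+p,\pm z_2)$, with the sign of $\det\gamma'$. Then $|\gamma z-\gamma_0z|\le5W+|z|W/T$. Telescoping gives
$$|\gamma^jz-\gamma_0^jz|\le C_1W\qquad(|z|\le16t,\ |j|\le21).\tag{9}$$

A shortest path from the trajectory to $V$ is a segment of length $\delta$. Following it, we find $z\in U$ with
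$$\operatorname{dist}(z,I)\le\delta-2C_1W,\qquad\tilde\rho(z)\le2C_1W.$$
In particular $|z|\le16t$ and $|z_2|\le\delta$. Choose even integers $j_\pm$ with $|j_\pm|\le21$ such that $z^\pm=\gamma_0^{j_\pm}z=(z_1^\pm,z_2)$ satisfies $\pm z_1^\pm\in[t,5t]$.

For $j$ between $0$ and $j_\pm$, the point $\gamma_0^jz$ is no farther from $I$ than $z$ is. So $\gamma^jz\in U$ by (9). It follows that $\tilde\rho(\gamma^{j_\pm}z)=\tilde\rho(z)$, and hence $\tilde\rho(z^\pm)\le3C_1W$.

The segment $I$ rotated by $\varphi$ lies in $U$ and projects to $X_{x,\theta+\varphi}$. Since $|\varphi|\le0.3$, it contains both points $(z_1^\pm,z_1^\pm\tan\varphi)$. Choose the sign so that $z_2z_1^\pm\tan\varphi\ge0$. As $t|\varphi|\le|z_1^\pm\tan\varphi|\le\delta/2$, the chosen point is within $\delta-t|\varphi|$ of $z^\pm$. This proves (8).

Now let $a=2^i\cdot3C_1W\le6t$ with $i\ge0$, and fix $x$. Let $\mathcal B_a(x)$ be the set of recurrent directions with $a<\delta\le2a$. Divide the circle into arcs with lengths in $[a/(40t),a/(20t)]$, and let $J$ be an arc meeting $\mathcal B_a(x)$.

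By (8), $\delta\le3a$ on all of $J$. If $\theta,\theta'\in J\cap\mathcal B_a(x)$, apply (8) at both points and add the two inequalities. This gives $|\theta-\theta'|\le3C_1W/t$. Hence
$$|\mathcal B_a(x)|\lesssim\frac Wa\,|\{\theta:\delta(x,\theta)\le3a\}|.$$
By (7), $\mathrm{vol}\{\delta\le3a\}\lesssim mta$. So each of the $O(\log T)$ values of $a$ contributes $O(mWt)$. The remaining set $\{\delta\le3C_1W\}$ has volume $O(mWt)$, again by (7). ∎

For $r(x)>200W$ we define a stopping time. Let $s(x,\theta)$ be the least $t\in\{W,2W,4W,\dots\}$, $t\le T$, for which

* the trajectory meets $Z_{100W}$ at some time $|\tau|\le10t$, or
* $(x,\theta)$ is $t$-recurrent.

If there is no such $t$, put $s=T$. Neither alternative can hold for $t\le10W$, so $s>10W$ once $T_0$ is large. By (7) and Lemma 5, the first alternative holds on a set of volume $O(mWt)$. Together with Lemma 8 this gives
$$\iint_{r(x)>200W}\frac{dx\,d\theta}{s(x,\theta)}\lesssim\frac AT+mW\log^2T.\tag{10}$$

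## 4. Wave packets and the proof of Theorem 4

Fix a real radial $b_0\in C_c^\infty(B(0,1))$ with $\|b_0\|_2=1$. Put $b(z)=W^{-1}b_0(z/W)$ and $\psi_\xi(z)=b(z)e^{i\xi\cdot z}$.

Fix $x$ with $r(x)>200W$, and let $F$ be the unfolding on $B(0,r(x))$ with $dF(0)=\mathrm{id}$. Define
$$\nu_\xi(f)=\langle f(\sqrt H)F_*\psi_\xi,F_*\psi_\xi\rangle,\qquad\nu^0_\xi(f)=\sum_{\gamma\in\Gamma_x}\chi(\gamma)\langle f(|D|)\psi_\xi,\psi_\xi\circ\gamma^{-1}\rangle.$$
The functional $\nu_\xi$ is positive. By Cauchy–Schwarz,
$$|\nu_\xi^0(f)|\lesssim\int|f(|\eta|)|\,|\hat b(\eta-\xi)|^2\,d\eta.\tag{11}$$
Call a quantity *negligible* if it is $O_{\varepsilon,M}(T^{-M})$ for every $M$.

**Lemma 9.** (a) For every $\xi$, $\nu_\xi(f_W^\pm)=\nu_\xi^0(f_W^\pm)$.

(b) If $1/2\le|\xi|\le2$ and $s=s(x,\arg\xi)$, then $\nu_\xi(f_{s/2}^\pm)-\nu_\xi^0(f_{s/2}^\pm)$ is negligible.

*Proof.* Write $\psi=\psi_\xi$ and $v(\tau)=\cos(\tau|D|)\psi$. Then $v(\tau)$ is supported in $|z|\le|\tau|+W$.

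(a) For $|\tau|\le W$, (3) gives $\cos(\tau\sqrt H)F_*\psi=F_*v(\tau)$. Integrate against the Fourier transform of $f_W^\pm$ and use (4).

(b) Rotate coordinates so that $\xi=|\xi|\mathbf e$.

*Step 1: the free packet stays in a tube.* Put $\alpha=W/(100T)$, so that $\alpha W=T^{2\varepsilon}/100$. Let $\beta$ be a smooth cutoff at scale $\alpha$, equal to 1 on $B(\xi,\alpha)$ and supported in $B(\xi,2\alpha)$. Since $\hat\psi(\eta)=W\hat b_0(W(\eta-\xi))$, the function $(1-\beta(D))\psi$ is negligible in every Sobolev norm.

For $|\tau|\le T$, the kernel of $\beta(D)e^{\pm i\tau|D|}$ is
$$(2\pi)^{-2}\int e^{i(z\cdot\eta\pm\tau|\eta|)}\beta(\eta)\,d\eta.$$
On $\operatorname{supp}\beta$ we have $|\tau\eta_2|/|\eta|\le W/20$. Suppose $|z_2|\ge W$. In the variable $\eta_2/\alpha$, the phase then has first derivative at least $\alpha W/2$ in modulus. Its higher derivatives are $O(T\alpha^2)=O(\alpha W)$. Repeated integration by parts shows that the kernel and its gradient are negligible there. Thus $v$ and $\nabla v$ are negligible on $|z_2|\ge2W$, both pointwise and in $L^2$.

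*Step 2: transfer to $\Omega$.* By the definition of $s$, the trajectory avoids $Z_{100W}$ for $|\tau|\le5s$. Unfold on the $6W$-neighbourhood $U$ of $I_{s/2}$. This set is covered by $O(T)$ discs of radius $7W$ centred on $I_{s/2}$, and on each of them $\Pi F$ is at most two-to-one. So there are $O(T)$ returns, and $\|F_*\|_{L^2\to L^2}\lesssim T^{1/2}$.

Let $\zeta(z_2)$ be a smooth cutoff equal to 1 for $|z_2|\le2W$ and supported in $|z_2|\le3W$. For $|\tau|\le s/2$, the function $\zeta v(\tau)$ is supported within $4W$ of $I_{s/2}$. By (3),
$$(\partial_\tau^2+H)F_*(\zeta v)=F_*([-\Delta,\zeta]v),$$
and the right side is negligible by Step 1. Duhamel's formula shows that $\cos(\tau\sqrt H)F_*\psi-F_*(\zeta v(\tau))$ is negligible in $L^2$.

Let $f=f_{s/2}^\pm$. Integrate against $\hat f$, apply (4), and remove $\zeta$ using Step 1. Up to a negligible error,
$$\nu_\xi(f)=\sum_\gamma\chi(\gamma)\langle f(|D|)\psi,\psi\circ\gamma^{-1}\rangle,\tag{12}$$
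where the sum is over the returns with $\operatorname{dist}(\gamma0,I_{s/2})\le5W$. If the reflection in $\Gamma_x$ is missing from this sum, its term in $\nu_\xi^0(f)$ is negligible by Step 1.

*Step 3: the other returns.* Let $\gamma\notin\Gamma_x$ occur in (12), with $\gamma0=(p,p')$. Then $|p'|\le5W$ and
$$195W<r(x)-5W\le|p|\le s/2+5W<s.$$
Choose $t=2^iW$ with $t\le|p|<2t$. Then $t<s$ and $r(x)\le3t$. Neither stopping alternative holds at $t$, so $|\gamma'\mathbf e-\mathbf e|>W/T$. Hence $|\gamma'\xi-\xi|>50\alpha$.

Up to negligible errors, the Fourier transforms of $f(|D|)\psi$ and $\psi\circ\gamma^{-1}$ are supported in the disjoint discs $B(\xi,2\alpha)$ and $B(\gamma'\xi,2\alpha)$. So this term is negligible. ∎

**Proof of Theorem 4.** By positivity, (5), (11) and Lemma 9,
$$|\nu_\xi(\mathbf 1)-\nu_\xi^0(\mathbf 1)|\lesssim
\begin{cases}T^{-1}+\int w_{s/2}(|\eta|)\,|\hat b(\eta-\xi)|^2d\eta,&1/2\le|\xi|\le2,\\[2pt]
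\int w_W(|\eta|)\,|\hat b(\eta-\xi)|^2d\eta,&\text{otherwise.}\end{cases}$$

In the second case, either $\big||\eta|-1\big|\ge1/4$ or $|\eta-\xi|\ge1/4$. So the integral over these $\xi$ is $O(W^{-2})=O(1/T)$.

In the first case, fix the direction of $\xi$ and rotate it to $\mathbf e$. We have
$$\int_{\mathbb R}|\hat b(\eta-\omega\mathbf e)|^2d\omega\lesssim W(1+W|\eta_2|)^{-2}.$$
The right side has uniformly bounded integral over circles centred at $0$. Also $\int_0^\infty w_{s/2}\lesssim1/s$. Therefore
$$\int|\nu_\xi(\mathbf 1)-\nu_\xi^0(\mathbf 1)|\,d\xi\lesssim\int_0^{2\pi}\frac{d\theta}{s(x,\theta)}.\tag{13}$$

For $h\in L^1(\Omega)$ and almost every $y\in\Omega$, put
$$\mathcal Ah(y)=\int b(z)^2\,h\big(X_{y,\arg z}(|z|)\big)\,dz.$$
Invariance of $\mathrm{vol}$ gives $\int\mathcal Ah=\int h$. Plancherel's theorem and Fourier inversion give
$$\int\nu_\xi(\mathbf 1)\frac{d\xi}{(2\pi)^2}=\mathcal Ae(x),\qquad\int\nu_\xi^0(\mathbf 1)\frac{d\xi}{(2\pi)^2}=\sum_{\gamma\in\Gamma_x}\chi(\gamma)\int b(z)^2\kappa(|\gamma z-z|)\,dz.$$
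If $d(x)\le r(x)/4$, the last expression equals $\mathcal Ae_0(x)$, because all points within $W$ of $x$ have the same nearest side and satisfy $2d<r$. Otherwise both it and $\mathcal Ae_0(x)$ equal $1/4\pi+O(r(x)^{-3/2})$. So (13), (10) and (2) yield
$$\int_{r>200W}|\mathcal A(e-e_0)|\lesssim A/T+mW\log^2T.$$

On the remaining region, Lemmas 5–7 and (2) give
$$\int_{r\le200W}|\mathcal A(e-e_0)|\le\int_{Z_{201W}}|e-e_0|\lesssim mW\log T+(mW+n^2)\log(2+N).$$
Since $e_0$ is bounded and $n\le m$, these two estimates first show that $\log(2+N)\lesssim\log(A+mT)$. Combined with (6), they then prove the theorem. ∎

**Proof of Theorem 3.** On a side of a fixed polygon, $r$ is at least a constant times the distance to the nearer endpoint. So $\mathcal L(t)\le C_Pt$ for all $t$, and this bound is scale invariant. Apply Theorem 4 to $\sqrt\lambda\,P$ with $T=\lambda^{2/3}$. ∎

## 5. Thin parts

A *channel* in a polygonal set $\Omega$ is a subset which, in suitable Cartesian coordinates, has the form
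$$Q=\{0<z_1<a,\ 0<z_2<h(z_1)\}.$$
Here $h$ is affine and positive on $[0,a]$, and $|h'|\le1$. We require that the bottom and top (the *walls*) lie in the interiors of sides, and that the two ends (the *cuts*) are chords of $\Omega$.

**Lemma 10.** Let $\Omega$ have $n$ sides and let $t>0$. There are $O(n)$ channels with disjoint closures and $h\le5t$ with the following property. If $\ell$ is their total wall length and $\Omega'$ is $\Omega$ with their closures removed, then
$$\mathcal L_\Omega(t)\le\ell+Cnt,\qquad\mathcal L_{\Omega'}(t)\le Cnt.$$

*Proof.* Rotate so that no side is horizontal or vertical. The vertical chords from the vertices divide $\Omega$ into $O(n)$ trapezoids, some of which may be triangles. In each one take the sub-trapezoid where vertical chords are shorter than $4t$. Call its top and bottom its walls. Do the same with horizontal chords. This gives $O(n)$ *thin trapezoids*.

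Every $q\in\partial\Omega\cap Z_t$ is within $3t$, along its side, of a vertex or of a wall of a thin trapezoid. To see this, suppose $q$ is farther than $3t$ from the ends of its side $\Sigma$. By symmetry assume that $\Sigma$ has slope in $[-1,1]$ and that $\Omega$ lies above it. The parallelogram
$$\{q'+(0,u):q'\in\Sigma,\ |q'-q|<3t,\ 0<u<4t\}$$
contains the open half-disc of radius $2t$ about $q$. Since $r(q)\le t$, it meets $\partial\Omega$. So an interval of points $q'$ have vertical chords shorter than $4t$, as required.

The edge vectors of the two walls of a thin trapezoid differ by at most $4t$. Discard the trapezoids that have a wall shorter than $1000t$. In the others, the walls make an angle less than $1/100$.

Number the sides of $\Omega$, and call the wall on the lower-numbered side the base. Take the normal chords issuing from base points at distance more than $100t$ from the ends of the base. They form a channel with $h\le5t$, whose walls cover those of the trapezoid except for length $O(t)$. Thus the channel walls cover $\partial\Omega\cap Z_t$ except for length $O(nt)$.

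Each channel is at distance at least $90t$ from the ends of its trapezoid. Its intrinsic $50t$-neighbourhood therefore meets only its own two sides. If the closures of two channels meet, they have the same pair of sides and the same base side, so they can be merged into one channel. After merging, the closures are disjoint and the first inequality holds.

The points of $\partial\Omega'$ within distance $t$ of a cut have total length $O(nt)$. At any other point $q\in\partial\Omega'$, the closed balls of radius $t$ in $\Omega$ and in $\Omega'$ agree. So $r_\Omega(q)>t$ implies $r_{\Omega'}(q)>t$. This gives the second inequality. ∎

**Lemma 11.** Let $Q$ be a channel with $h\le5t$, where $t\ge1$. With Neumann walls and Dirichlet cuts,
$$N(Q)\ge|Q|/4\pi+ca-Ct.$$
With Dirichlet walls and Neumann cuts,
$$N(Q)\le|Q|/4\pi-c|Q|/t+Ct.$$

*Proof.* Two copies of $Q$ joined along their tops form a rectangle with sides $a$ and $\pi R=h(0)+h(a)\le10t$. Put $f(u)=(1-u^2/R^2)_+^{1/2}$. Bracketing along the common top gives, in the two cases respectively,
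$$2N(Q)\ge\frac a\pi\sum_{j\ge0}f(j)-R-1,\qquad2N(Q)\le\frac a\pi\sum_{j\ge1}f(j)+R.$$
Now $\frac a\pi\int_0^Rf=2|Q|/4\pi$, and $-f'(u)\ge u/R^2$ on $(0,R)$. Writing $\{u\}$ for the fractional part, we get
$$\sum_{j\ge0}f(j)-\int_0^Rf=\int_0^R(-f')(1-\{u\})\,du\ge c,$$
$$\int_0^Rf-\sum_{j\ge1}f(j)=\int_0^R(-f')\{u\}\,du\ge c\min(1,R).$$
Finally, $a\min(1,R)\gtrsim|Q|/t$. ∎

We need the classical polygonal isoperimetric inequality in the following form. A closed polygonal line with at most $n$ edges, possibly self-intersecting, of length $L$ and signed area $A>0$, satisfies
$$L^2\ge L_n^2A,\quad\text{with equality only for the regular $n$-gon.}\tag{14}$$
We recall the proof. A maximiser of signed area at given length exists. By induction on $n$, none of its vertices lies on the segment between its neighbours. Moving a vertex along the ellipse with foci at its neighbours shows that the maximiser is equilateral. If $\hat z_j$ are the discrete Fourier coefficients of its vertices, then
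$$L^2=4n^2\sum_j\sin^2(\pi j/n)|\hat z_j|^2,\qquad A=\frac n2\sum_j\sin(2\pi j/n)|\hat z_j|^2.$$
Comparing termwise gives (14).

Say that a polygonal set has *type* $(n,\sigma)$ if its sides are divided into *old* and *new* ones so that each component has at most $n$ old sides, and the new sides have total length at most $\sigma$. A chord cuts a polygon into two polygons, each meeting every original side in a connected set. Hence removing channels whose cuts have total length $\sigma'$ turns type $(n,\sigma)$ into type $(n,\sigma+\sigma')$.

**Lemma 12.** A polygonal set of type $(n,\sigma)$, with perimeter $L$, area $A$ and component areas $A_i$, satisfies
$$L+6\sigma\ge L_n\sum_i\sqrt{A_i}\ge L_n\sqrt A.$$

*Proof.* It suffices to treat one component. If it has no old side, the usual isoperimetric inequality suffices. Otherwise join the initial points of the old sides in cyclic order. This gives a closed line $K$ with at most $n$ edges and length at most $L$.

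Each edge of $K$ replaces an arc consisting of one old side followed by new sides. Triangulating each arc from its initial point shows that
$$|A-\operatorname{area}(K)|\le L\sigma/2.\tag{15}$$
By (14) and $L_n^2<24$, we get $L_n^2A\le L^2+12L\sigma\le(L+6\sigma)^2$. ∎

## 6. Proof of Theorem 2

Let $\Omega=\sqrt\lambda\,P$. It has area $A=\lambda\ge n^4$; call its perimeter $L$. Put
$$T=(A/n)^{2/3},\qquad W=T^{1/2+\varepsilon},\qquad t=WA^\varepsilon,\qquad E=nt\log^2A.$$
Then $T\ge\sqrt A$, $W\ge n$, $A/T\le nt$ and $t\le A^{1/3+2\varepsilon}=o(\sqrt A)$. Also $E\lesssim n^{2/3}A^{1/3+3\varepsilon}$. Since $\varepsilon$ is arbitrary, it suffices to prove the theorem with error $O(E)$.

**The regular polygon.** On a side of a regular polygon, $r$ is at least half the distance to the nearer endpoint. So Theorem 4 applies with $m=4n$ and gives the last assertion of Theorem 2.

**Cutting.** For general $P$, apply Lemma 10 at scale $t$. Let $\ell$ be the total wall length and $\sigma\lesssim nt$ the total cut length. The remaining set $\Omega'$ has $O(n)$ sides and type $(n,\sigma)$. Call its area $A'$ and its perimeter $L'$. By Lemma 12,
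$$\mathcal D:=L'+6\sigma-L_n\sqrt{A'}\ge0.$$

We claim that
$$\mathcal L_{\Omega'}(s)\lesssim\mathcal D+ns\qquad(s\ge t).\tag{16}$$
If $s\ge\sqrt{A'}/50$, this follows from $L'\le\mathcal D+5\sqrt{A'}$. Otherwise apply Lemma 10 to $\Omega'$ at scale $s$, and let $\ell_s$ be the resulting wall length. The area removed is at most $5s\ell_s$. Lemma 12, applied to what remains, gives
$$L'-\ell_s+6\sigma+Cns\ge L_n\sqrt{A'}-\frac{25s\ell_s}{\sqrt{A'}}\ge L_n\sqrt{A'}-\frac{\ell_s}2.$$
So $\ell_s\lesssim\mathcal D+ns$, and Lemma 10 gives (16).

**The Weyl law on $\Omega'$.** For $s\le t$ we have $\mathcal L_{\Omega'}(s)\lesssim nt$. With (16), this shows that Theorem 4 applies to $\Omega'$ with
$$m=C(nt/W+\mathcal D/t).$$
By (1), $L'\lesssim nt+A/t$, so $m\lesssim A$. For large $A$, the error in Theorem 4 is therefore at most
$$CE+C\mathcal DA^{-\varepsilon}\log^2A\le CE+\mathcal D/8\pi.$$

**Bracketing.** For the Neumann problem, impose Dirichlet conditions on the cuts. This lowers the counting function. For the Dirichlet problem, impose Neumann conditions on the cuts, which raises it. Add the estimate for $\Omega'$ to those of Lemma 11 for the channels. With $Y_+=\ell$ and $Y_-=(A-A')/t$, we obtain
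$$\pm\Big(N_P^\pm(\lambda)-\frac A{4\pi}\Big)\ge\frac{L_n\sqrt{A'}}{4\pi}+\frac{\mathcal D}{8\pi}+cY_\pm-CE.$$
In both cases $\sqrt A-\sqrt{A'}\le5tY_\pm/\sqrt A$, and $t/\sqrt A\to0$. For large $A$, and with a smaller $c$, it follows that
$$\pm\Big(N_P^\pm(\lambda)-\frac A{4\pi}\Big)\ge\frac{L_n\sqrt A}{4\pi}+c(\mathcal D+Y_\pm)-CE.\tag{17}$$
Since $L-L_n\sqrt A\le\mathcal D+\ell$, Theorem 2 follows. ∎

## 7. Proof of Theorem 1

**Parts (i) and (ii).** Put $\mathcal E=n^{2/3}k^{1/3+\varepsilon}$, which is $o(k)$ uniformly for $n^4\le k$. Let $\Lambda=4\pi k-2L_n\sqrt{\pi k}$ and $\Lambda_\pm=\Lambda\pm C'\mathcal E$.

The function $(\lambda+L_n\sqrt\lambda)/4\pi$ equals $k+O(1)$ at $\Lambda$ and has derivative at least $1/4\pi$. For large $C'$, Theorem 2 therefore gives $N_P^+(\Lambda_+)\ge k+1$ for all $P\in\mathcal P_n$, and $N_{R_n}^+(\Lambda_-)\le k$. Hence
$$\Lambda_-<\mu_k(R_n)\le\sup_{\mathcal P_n}\mu_k\le\Lambda_+,$$
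which is (i).

If $\mu_k(P)\ge\mu_k(R_n)$, then $N_P^+(\Lambda_-)\le k$. Theorem 2 then gives $(L(P)-L_n)\sqrt k\lesssim\mathcal E$, which is (ii).

**Part (iii).** Regard polygons as $n$-tuples of vertices, with repetitions allowed. By (ii), compactness and the equality case of (14), the vertices of $P$ converge to those of $R_n$ as $k\to\infty$, up to rigid motions. So $P$ is a convex $n$-gon for large $k$.

By [CM, Proposition 2.1], every convex unit-area $n$-gon $P$ admits a congruent copy $R$ of $R_n$ with
$$d_{\mathrm H}(\partial P,\partial R)^2\le C_n\big(L(P)^2-L_n^2\big).$$
With (ii), this gives the stated rate.

For fixed large $k$, a maximising sequence can be chosen with $\mu_k\ge\mu_k(R_n)$. Up to rigid motions, it then lies in a compact family of convex $n$-gons near $R_n$. On that family $\mu_k$ is continuous, by piecewise affine changes of variables. So a maximiser exists.

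**Part (iv).** By (ii) with $\varepsilon<2\delta/3$, we have $L(P_k)\to2\sqrt\pi$. Bonnesen's inequality for domains bounded by a rectifiable Jordan curve [O] states that
$$L^2-4\pi A\ge\pi^2(r_{\rm out}-r_{\rm in})^2,$$
where $r_{\rm out}$ and $r_{\rm in}$ are the circumradius and inradius. So both radii tend to $\pi^{-1/2}$, which proves (iv).

**Part (v).** The analogue of (i) follows as above, with $\Lambda=4\pi k+2L_n\sqrt{\pi k}$.

Now fix $n$, take $\varepsilon$ small, and suppose $\lambda_k(P)\le\lambda_k(R_n)$. Then $N_P^-(\Lambda_+)\ge k$. So (17) at $\lambda=\Lambda_+$ gives
$$\mathcal D+(A-A')/t\lesssim_n k^{1/3+3\varepsilon}.\tag{18}$$

Scale back to unit area and let $k\to\infty$. Then $\mathcal D\to0$, $\sigma\to0$, $t\to0$ and $A'\to1$. By Lemma 12, $\sum\sqrt{A_i}\to1$, so one component of $\Omega'$ has area tending to 1. By (15), its line $K$ has signed area tending to 1. The length of $K$ is at most $L_n+o(1)$. By (14), $K$ converges to $R_n$ up to rigid motions.

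This component therefore has $n$ old sides, and they converge to the sides of $R_n$. They lie in distinct sides of $P$, in the same cyclic order. The vertices of $P$ are the intersections of the lines of consecutive sides, so they converge to the vertices of $R_n$.

For large $k$, such a polygon has no channel of width at most $5t$. Indeed, nonadjacent sides stay a fixed distance apart. The inner normals of adjacent sides make an angle at most $2\pi/3+o(1)$, whereas those of the walls of a channel make an angle at least $3\pi/4$.

Thus $\Omega'=\Omega$, and (18) says that $L(P)-L_n\lesssim_nk^{-1/6+3\varepsilon}$. The proof of (iii) now applies unchanged. ∎

## References

[AF] P. R. S. Antunes, P. Freitas, *Optimal spectral rectangles and lattice ellipses*, Proc. R. Soc. A 469 (2013), 20120492.

[BBG] M. van den Berg, D. Bucur, K. Gittins, *Maximising Neumann eigenvalues on rectangles*, Bull. Lond. Math. Soc. 48 (2016), 877–894.

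[CM] M. Caroccia, F. Maggi, *A sharp quantitative version of Hales' isoperimetric honeycomb theorem*, J. Math. Pures Appl. 106 (2016); arXiv:1410.6128.

[FL1] R. L. Frank, S. Larson, *Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains*, Invent. Math. 241 (2025).

[FL2] R. L. Frank, S. Larson, *Semiclassical inequalities for Dirichlet and Neumann Laplacians on convex domains*, Comm. Pure Appl. Math. 79 (2026); arXiv:2410.04769.

[GL] K. Gittins, S. Larson, *Asymptotic behaviour of cuboids optimising Laplacian eigenvalues*, Integral Equations Operator Theory 89 (2017); arXiv:1703.10249.

[I1] V. Ivrii, *Weyl's asymptotic formula for the Laplace–Beltrami operator in Riemannian polyhedra and in domains with conic singularities of the boundary*, Dokl. Akad. Nauk SSSR 288 (1986), 35–38.

[I2] V. Ivrii, *100 years of Weyl's law*, Bull. Math. Sci. 6 (2016).

[LL] R. S. Laugesen, S. Liu, *Optimal stretching for lattice points and eigenvalues*, arXiv:1609.06172.

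[LX] S. Luo, B. Xie, *The regular N-gon maximizes first positive Neumann eigenvalue among simple polygons with at most N sides and fixed area*, arXiv:2611.26729.

[M] N. F. Marshall, *Stretching convex domains to capture many lattice points*, arXiv:1707.00682.

[O] R. Osserman, *Bonnesen-style isoperimetric inequalities*, Amer. Math. Monthly 86 (1979), 1–29.

[P] G. Pólya, *On the eigenvalues of vibrating membranes*, Proc. London Math. Soc. 11 (1961), 419–433.

[PW] L. E. Payne, H. F. Weinberger, *An optimal Poincaré inequality for convex domains*, Arch. Rational Mech. Anal. 5 (1960), 286–292.

[S] R. Seeley, *A sharp asymptotic remainder estimate for the eigenvalues of the Laplacian in a domain of $\mathbb R^3$*, Adv. Math. 29 (1978), 244–269.

[TW] Q. Tang, Z. Wang, *Strict Dirichlet Pólya inequality for simply connected planar domains*, arXiv:2610.13139.

[V] D. G. Vasil'ev, *Two-term asymptotic behavior of the spectrum of a boundary value problem in the case of a piecewise smooth boundary*, Dokl. Akad. Nauk SSSR 286 (1986), 1043–1046.
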